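# Minimax estimation of norms and quadratic functionals of a probability density over arbitrary solid classes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study estimation of the $\mathbb L_2$-norm of a probability density and, more generally, of diagonal quadratic functionals and their square roots. The only assumption on the class is that it is solid: it is closed under sign changes and shrinkage of the coefficients in some orthonormal system. For every such class, every such functional and every sample size we determine the minimax risk up to absolute constants. We also find the price for adaptation over collections of such classes. The proofs rest on a general selection theorem, which we also apply to $\mathbb L_p$-norms and other integral functionals. The main results hold in the Gaussian sequence model as well.

## 1. Introduction

Let $X_1,\dots,X_n$ be independent random vectors in $\mathbb R^d$ with unknown density $f$, and let $\Psi(f)$ be a real functional. The risk of an estimator $\widetilde\Psi$ and the minimax risk on a class $\mathcal F$ are
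$$
\mathcal R_n[\widetilde\Psi,f]=\big(\mathbb E_f[\widetilde\Psi-\Psi(f)]^2\big)^{1/2},\qquad
\mathcal R_n[\Psi;\mathcal F]=\inf_{\widetilde\Psi}\sup_{f\in\mathcal F}\mathcal R_n[\widetilde\Psi,f].
$$

When $\Psi$ is linear and $\mathcal F$ is convex, the order of the minimax risk is given by a modulus of continuity [Donoho and Liu (1991)]. Goldenshluger and Lepski (2020a) begin their study of the norms $\|f\|_p$ by noting that nothing comparable exists for nonlinear functionals, not even for quadratic ones.

Quadratic functionals have indeed been treated one family of classes at a time. In the density model, Hölder and Sobolev classes were studied by Bickel and Ritov (1988), Birgé and Massart (1995) and Laurent (1996). Nikolskii classes were studied by Goldenshluger and Lepski (2020a,b) and by Cleanthous, Georgiadis and Lepski (2024). In the Gaussian model, Donoho and Nussbaum (1990) and Fan (1991) treat quadratically convex sets, on which quadratic estimators suffice. Cai and Low (2005) showed that such estimators can be suboptimal without quadratic convexity, and found the rates for $\ell_p$- and Besov bodies. Sparse vectors are covered by Collier, Comminges and Tsybakov (2017). For the related detection problem, results on general families of sets appear in Neykov (2023), Jia and Polyanskiy (2025), and Abdalla, Paouris and Vershynin (2026).

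This paper makes two contributions. The first is an optimality theory for diagonal quadratic functionals $Q$ over all solid classes. We prove that
$$
\mathcal R_n[Q;\mathcal F]\asymp\Omega_n+\omega_n,\qquad \mathcal R_n[\sqrt Q;\mathcal F]\asymp\sqrt{\Omega_n},
$$
with absolute constants. Here $\omega_n$ is the usual modulus of continuity, and $\Omega_n$ is its analogue with one of the two points replaced by a prior. No convexity, smoothness or regularity of the rates is assumed, and no logarithmic factor is lost.

The second is a general technique for upper bounds. We show that on any solid class the data can locate a small set of coordinates that carries all of $Q$ except $O(\Omega_n)$.

Section 2 states the results on quadratic functionals and norms. Section 3 presents the selection theorem and further applications. The proofs occupy Sections 4 and 5, and two auxiliary statements are proved in the Appendix. Unless stated otherwise, $c,C,c_1,C_1,\dots$ are positive absolute constants, and $\asymp$ means equality up to such constants.

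## 2. Quadratic functionals and the $\mathbb L_2$-norm

Fix a probability density $f_0$ on $\mathbb R^d$ and an orthonormal system $(\varphi_j)$ in $\mathbb L_2(f_0\,dx)$ with $\int\varphi_jf_0=0$. For $\theta\in\ell_2$ put
$$
f_\theta=f_0\Big(1+\sum_j\theta_j\varphi_j\Big).
$$

**Definition 1.** A nonempty set $K\subset\ell_2$ is *solid* if $\theta\in K$ and $|\eta_j|\le|\theta_j|$ for all $j$ imply $\eta\in K$. If also $f_\theta\ge0$ for all $\theta\in K$, we call $\{f_\theta:\theta\in K\}$ a *solid class of densities* and identify it with $K$.

Since $f_\theta+f_{-\theta}=2f_0$, every member of such a class satisfies
$$
0\le f_\theta\le2f_0,\qquad \|\theta\|\le1. \tag{2.1}
$$
Ellipsoids, isotropic and anisotropic Besov bodies, and sets of vectors with sparse, group-sparse or tree-structured envelopes are solid. So are arbitrary unions and intersections of solid sets.

We consider the functionals
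$$
Q(\theta)=\sum_jq_j\theta_j^2,\qquad q_j\ge0,
$$
and assume that $Q$ is finite on $K$. Alongside the density model we use the Gaussian model
$$
Y_j=\theta_j+n^{-1/2}\xi_j,\qquad \xi_j\ \text{i.i.d. }\mathcal N(0,1), \tag{2.2}
$$
in which $n>0$ is real. *Theorems 1–3 hold in the density model for every solid class of densities, and in model (2.2) for every solid set.*

Throughout, a prior is a finitely supported probability measure. A prime on a random vector denotes an independent copy unless stated otherwise.

**Definition 2.** For $D\ge1$ let
$$
\Omega_n(D)=\Omega_n(D;K)=\sup\big\{\mathbb E_\pi Q(\theta):\ \pi\text{ a prior on }K,\ \ \mathbb E_\pi e^{n\langle\theta,\theta'\rangle}\le2^D\big\},
$$
$$
\omega_n=\omega_n(K)=\sup\big\{|Q(\theta)-Q(\eta)|:\ \theta,\eta\in K,\ \|\theta-\eta\|\le n^{-1/2}\big\}.
$$
We write $\Omega_n=\Omega_n(1)$.

The constraint defining $\Omega_n$ is the second moment condition of Ingster's lower bound method; see Ingster and Suslina (2003).

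### 2.1. The minimax risk

**Theorem 1.** *For every solid $K$, every $Q$ and every $n$,*
$$
c(\Omega_n+\omega_n)\le\mathcal R_n[Q;K]\le C(\Omega_n+\omega_n),\qquad
c\sqrt{\Omega_n}\le\mathcal R_n[\sqrt Q;K]\le C\sqrt{\Omega_n}.
$$

To obtain the $\mathbb L_2$-norm, let $f_0\in\mathbb L_2(\mathbb R^d)$ be constant on each cell of a finite or countable partition. Let each $\varphi_j$ be supported in one cell, and let $q_j$ be the value of $f_0$ on that cell. The uniform density on $[0,1]^d$ is the simplest case; unbounded and heavy-tailed $f_0$ are also allowed. Then
$$
Q(\theta)=\|f_\theta-f_0\|_2^2\le\|f_0\|_2^2,\qquad\|f_\theta\|_2^2=\|f_0\|_2^2+Q(\theta).
$$
On $[0,\|f_0\|_2^2]$ the derivative of $x\mapsto(\|f_0\|_2^2+x)^{1/2}$ is of order $1/\|f_0\|_2$. Moreover, $\omega_n\le2\|f_0\|_\infty n^{-1/2}$. This gives the following.

**Corollary 1.** *In this setting the minimax risk of estimating $\|f\|_2$ is $\asymp(\Omega_n+\omega_n)/\|f_0\|_2$, and that of estimating $\|f-f_0\|_2$ is $\asymp\sqrt{\Omega_n}$. If $f_0$ is bounded, then $\|f\|_2$ can be estimated at the rate $n^{-1/2}$ if and only if $\Omega_n=O(n^{-1/2})$.*

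1. The last assertion extends to all solid classes the smoothness threshold $\beta\ge d/4$ known for Hölder classes.

2. For $k\ge1$ we have $\mathbb E\langle\theta,\theta'\rangle^k=\|\mathbb E\,\theta^{\otimes k}\|^2\ge\sum_j(\mathbb E\theta_j^k)^2$. Hence every prior in the definition of $\Omega_n$ satisfies
$$
\sum_j(\mathbb E\theta_j^k)^2\le k!\,n^{-k}. \tag{2.3}
$$
Suppose that $K$ is quadratically convex, that is, $\{(\theta_j^2):\theta\in K\}$ is convex. Then (2.3) with $k=2$, and priors with random signs, give
$$
\Omega_n\asymp\sup\Big\{Q(\theta):\theta\in K,\ \sum_j\theta_j^4\le n^{-2}\Big\}.
$$
This is the hardest-hyperrectangle picture of Donoho and Nussbaum (1990). On a general solid set the hyperrectangle must be chosen at random.

3. Solidity cannot be replaced by convexity. In model (2.2) take $q_j\equiv1$ and the truncated cone $K=\{0\le\theta_1\le1,\ \sum_{j\ge2}\theta_j^2\le\theta_1^2\}$; a similar cone is used by Jia and Polyanskiy (2025). By (2.3), $\Omega_n+\omega_n\to0$. Yet $e_1$ cannot be distinguished from $e_1+e_j$ with $j$ uniform on a large enough set, so the minimax risk does not tend to zero.

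### 2.2. Adaptive estimation

**Theorem 2.** *(a) Let $K_1,\dots,K_M$ be solid, let $Q^*$ be the supremum of $Q$ on their union, and put $r_k=\Omega_n(D;K_k)+\omega_n(K_k)$. Suppose that $0<Q^*<\infty$, $M\le2^D$ and $Q^*\le2^D\min_kr_k$. Then a single estimator $\widehat Q$ satisfies*
$$
\sup_{\theta\in K_k}\mathcal R_n[\widehat Q,f_\theta]\le Cr_k,\qquad k=1,\dots,M.
$$
*(b) For every solid $K$, every $D\ge1$ and every estimator $\widetilde Q$ with finite risk at $f_0$,*
$$
\sup_{\theta\in K}\mathcal R_n[\widetilde Q,f_\theta]\ge\Omega_n(D;K)-2^{D/2}\,\mathcal R_n[\widetilde Q,f_0].
$$

Multiplying $D$ by a constant changes $\Omega_n(D)$ by at most the same factor (Lemma 1 below). Thus, for polynomially many classes with polynomial rates, the risks $\Omega_n(\ln n;K_k)+\omega_n(K_k)$ are attainable simultaneously. Conversely, $f_0$ belongs to every solid class. If an estimator is more accurate than $\Omega_n(\ln n;K_k)$ by a power of $n$ on some solid class, then its risk on $K_k$ is at least of order $\Omega_n(\ln n;K_k)$.

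The price for adaptation is therefore the passage from $D=1$ to $D=\ln n$. For particular scales of classes, logarithmic prices were found by Efromovich and Low (1996), Cai and Low (2006), and Cleanthous, Georgiadis and Lepski (2024).

## 3. Selection of coordinates over a general solid class

### 3.1. Main results

For $A\subset\mathbb N$ put
$$
Q_A(\theta)=\sum_{j\in A}q_j\theta_j^2,\qquad s(A)=n^{-1}\Big(\sum_{j\in A}q_j^2\Big)^{1/2}.
$$
An unbiased estimator of $Q_A$ has bias $Q_{A^c}$ as an estimator of $Q$, and its second-order stochastic error is of order $s(A)$. A deterministic set cannot in general make both small. A data-driven set can.

**Theorem 3.** *Let $K$ be solid, $D\ge1$, and let $r\in(0,\infty)$ satisfy $r\ge\Omega_n(D)$. There is a set $A\subset\mathbb N$, depending on the observations and on independent randomization, such that for all $\theta\in K$*
$$
\mathbb E_\theta\,Q_{A^c}(\theta)\le Cr,\qquad D\,\mathbb E_\theta\,s(A)^2\le Cr^2. \tag{3.1}
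$$

Theorem 3 follows by duality from a statement about posterior distributions. Let $a$ be a random vector with finitely many values in $[0,\infty)^N$. Let $\theta_i=\sigma_ia_i$, where the $\sigma_i$ are independent symmetric signs, and let
$$
Y(t)=t\theta+W(t),\qquad v_i(t)=\mathbb E\big[a_i^2\mid Y(s),\,s\le t\big]. \tag{3.2}
$$
Here $W$ is a standard Brownian motion, and $a,\sigma,W$ are independent. The posterior at time $t$ depends on the path only through $Y(t)$.

**Proposition 1.** *Let $K\subset\mathbb R^N$ be solid, let $\tau_1,\dots,\tau_N>0$ and $D\ge1$. Suppose that every prior $\pi$ on $K$ with $\mathbb E_\pi e^{\langle\theta,\theta'\rangle}\le2^D$ satisfies $\mathbb E_\pi\sum_i\tau_i\theta_i^2\le D$. Then, whenever $a$ takes its values in $K$,*
$$
\mathbb E\sum_i\tau_i\min\{v_i(1),\tau_i\}\le CD.
$$

### 3.2. Discussion

**Scope.** The densities in a solid class have an integrable envelope. Nikolskii classes on all of $\mathbb R^d$ do not, so Theorem 1 does not contain the upper bounds of Goldenshluger and Lepski (2020b). The set in Theorem 3 comes from a minimax argument, and we make no claim about the cost of computing it.

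**Method of proof.** Three ideas are involved.

The first is to build a least favourable prior from an arbitrary one. We shrink each coordinate according to how well the posterior has found it, and show that the result satisfies the second moment condition (Lemma 3). If it did not, some tuple of coordinates would be informative about the others. The information that the data carry about this tuple would then obey a differential inequality that blows up in finite time. The main tool is the relative entropy identity of Verdú (2010). Borell's (1982) reverse hypercontractive inequality shows that the shrinkage does not remove too much (Lemma 4).

The second is to apply this construction to the posterior at every time and to integrate over time. Following the posterior as a martingale is an idea taken from stochastic localization [Eldan (2013)] and from pinning arguments [Montanari (2008)]. We give each level of $v_i/\tau_i$ its own time scale, which is what avoids logarithmic losses. The conclusion resembles the container theorems of Balogh, Morris and Samotij (2015) and Saxton and Thomason (2015).

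The third is to carry the selection rule from model (2.2) to the density model (Lemma 5). This uses the classical Fock space structure shared by Gaussian and Poisson noise; see Janson (1997) and, for a related comparison of likelihood ratios, Kunisky (2020).

### 3.3. Additional results

**$\mathbb L_p$-norms and integral functionals.** Following Goldenshluger and Lepski (2020a), consider $\Psi(f)=G\big(\int H(f)\big)$. The next result extends the theory of Birgé and Massart (1995) to solid classes.

**Theorem 4.** *Let $f_0$ be uniform on $[0,1]^d$, and let $K\ne\{0\}$ be solid with $f_\theta\ge b>0$ on the cube for all $\theta\in K$. Suppose that $H\in C^3[b,2]$, that $G$ is $C^1$ on $H([b,2])$, and that $H''$ and $G'$ do not vanish. Define $\Omega_n$ with $q_j\equiv1$, and put*
$$
\varepsilon_n=\inf_{\hat f}\sup_{\theta\in K}\big(\mathbb E_\theta\|\hat f-f_\theta\|_3^6\big)^{1/2},
$$
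*where $\hat f$ uses $\lfloor n/2\rfloor$ observations. Then for $n\ge8$, with constants depending on $G,H,b,K$,*
$$
c\,(\Omega_n+n^{-1/2})\le\mathcal R_n[\Psi;K]\le C\,(\Omega_n+n^{-1/2}+\varepsilon_n).
$$

The theorem covers $\|f\|_p$ for every $p\in(1,\infty)$, and the Shannon, Rényi and Tsallis entropies. Its bounds match whenever the density can be estimated in $\mathbb L_3$ at the rate $n^{-1/6}$, in the sense that $\varepsilon_n=O(n^{-1/2})$. We do not claim that they match in general.

**Permutation-invariant classes.** For these the modulus has a closed form. Let $\theta_{(1)}^2\ge\theta_{(2)}^2\ge\cdots$ be the ordered squared coordinates.

**Proposition 2.** *If $K\subset\mathbb R^N$ is solid and permutation invariant, and $q_j\equiv1$, then*
$$
\Omega_n\asymp\frac1n\min\Big\{\sqrt N,\ \sup_{\theta\in K}\sum_{j=1}^N\min\big[n\theta_{(j)}^2,\ \ln(e+N/j^2)\big]\Big\}.
$$

This extends the rates of Collier, Comminges and Tsybakov (2017) from $\ell_p$-balls to all Lorentz, Orlicz and other symmetric balls.

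## 4. Proofs of Theorems 1, 2 and 4

### 4.1. Preliminary remarks

**Lemma 1.** *Let $\theta\in K$ and $r>0$.*

*(a) For $m\le n$ and $1\le D'\le D$ we have $\Omega_m(D)\le(n/m)\Omega_n(D)$ and $\Omega_n(D)\le(D/D')\Omega_n(D')$.*

*(b) If $r\ge\Omega_n(D)$, then $\sum_{j:\,q_j>2nr/D}q_j\theta_j^2\le2r$.*

*(c) If $r\ge\omega_n$, then $\sum_{j:\,q_j\le2nr}q_j^2\theta_j^2\le4nr^2$.*

*Proof.* (a) Multiply the vectors in the support of a prior by $\sqrt{m/n}$ or by $\sqrt{D'/D}$. In the second case use Jensen's inequality.

(b) Otherwise some $\eta\in K$, supported on these coordinates, has $Q(\eta)=1.2r$. Then $n\|\eta\|^2\le0.6D\le D\ln2$. The point mass at $\eta$ gives $\Omega_n(D)\ge1.2r$, a contradiction.

(c) Denote the sum by $S^2$ and suppose that $S>2r\sqrt n$. Put $\delta_j=q_j\theta_j/(S\sqrt n)$ on these coordinates and $\delta_j=0$ elsewhere. Then $\delta_j$ lies between $0$ and $\theta_j$, and $\|\delta\|=n^{-1/2}$. Hence
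$$
\omega_n\ge Q(\theta)-Q(\theta-\delta)\ge\sum_j q_j\theta_j\delta_j=S/\sqrt n>2r,
$$
a contradiction. ∎

We split the data into a bounded number of independent parts. In model (2.2) this is done by adding independent noise. By Lemma 1(a), the bounds (3.1) remain valid, with a larger constant, for a set built from one part. Randomization can be averaged out of the final estimator without increasing its risk.

In the density model we may assume that $n\ge4$ when proving upper bounds. Indeed, (2.1) and point mass priors give $Q\le n\Omega_n/\ln2$ on $K$, so the zero estimator suffices for $n<4$.

### 4.2. Lower bounds

Let an estimator of $\Psi$ have maximal risk $R$ on $K$ and risk $R_0$ at $\theta_0\in K$. Let $L$ be the likelihood ratio of the mixture under a prior $\pi$ with respect to $\mathbb P_{\theta_0}$. As in Brown and Low (1996), the Cauchy–Schwarz inequality gives
$$
|\mathbb E_\pi\Psi-\Psi(\theta_0)|\le R+R_0\,(\mathbb E_{\theta_0}L^2)^{1/2}. \tag{4.1}
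$$

Take $\theta_0=0$. In model (2.2), $\mathbb E_0L^2=\mathbb E_\pi e^{n\langle\theta,\theta'\rangle}$. In the density model, $\mathbb E_0L^2=\mathbb E_\pi(1+\langle\theta,\theta'\rangle)^n$, which is no larger because $1+\langle\theta,\theta'\rangle\ge0$. This proves Theorem 2(b) and the bound $\mathcal R_n[Q;K]\ge\Omega_n/3$.

Next let $\theta,\eta\in K$ with $\|\theta-\eta\|\le n^{-1/2}$. Take $\theta_0=\theta/2$ and the point mass at $\eta/2$. Since $f_{\theta/2}\ge f_0/2$, in both models $\mathbb E_{\theta_0}L^2\le e^{1/2}$. Hence $\mathcal R_n[Q;K]\ge\omega_n/12$.

Finally let $\Psi=\sqrt Q$, and let $R\in(0,\infty)$ bound the maximal risk of some estimator. By (4.1), every prior with $\mathbb E_\pi e^{n\langle\theta,\theta'\rangle}\le2$ has $\mathbb E_\pi\sqrt Q\le3R$. Fix such a prior and suppose that $p=\pi\{Q>9R^2u\}>0$. Condition on this event and divide $\theta$ by $\sqrt z$, where $z=\log_2(2/p^2)\ge1$. By Jensen's inequality the new prior satisfies the same constraint. Therefore $u\le z$, that is, $p\le2^{(1-u)/2}$. Integrating over $u$ gives $\mathbb E_\pi Q\le36R^2$, so $\mathcal R_n[\sqrt Q;K]\ge\sqrt{\Omega_n}/6$.

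### 4.3. Upper bounds in Theorem 1

Split the data into four parts of size $m\asymp n$. Apply a selection rule to the first two parts to get sets $A'$ and $A''$, and put $A=A'\cup A''$. Let $\hat\theta'$ and $\hat\theta''$ be the vectors of empirical coefficients from the other two parts. Define
$$
\widehat Q=\sum_{j\in A}q_j\hat\theta_j'\hat\theta_j''.
$$

**Lemma 2.** *Let $\theta\in K$, $r>0$ and $r\ge\Omega_n$. Suppose that $\mathbb E_\theta Q_{(A')^c}(\theta)\le Cr$ and $\mathbb E_\theta s(A')^2\le Cr^2$. Then*
$$
\mathbb E_\theta(\widehat Q-Q(\theta))^2\le C\Big(r^2+n^{-1}\sum_{j:\,q_j\le2nr}q_j^2\theta_j^2\Big). \tag{4.2}
$$

*Proof.* We have $\mathbb P_\theta(j\notin A)=\mathbb P_\theta(j\notin A')^2$. Minkowski's inequality therefore bounds the bias:
$$
\big(\mathbb E_\theta Q_{A^c}(\theta)^2\big)^{1/2}\le\sum_jq_j\theta_j^2\,\mathbb P_\theta(j\notin A')\le Cr. \tag{4.3}
$$
By (2.1), the covariance operator of $\hat\theta'$ is at most $(2/m)I$. So for a symmetric Hilbert–Schmidt operator $B$,
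$$
\operatorname{var}\langle B\hat\theta',\hat\theta''\rangle\le\frac4m\|B\theta\|^2+\frac4{m^2}\|B\|_{HS}^2. \tag{4.4}
$$
If $A$ is infinite, we sum the series for $\widehat Q$ along indices at which the tails of $\sum_Aq_j^2$ fall below $4^{-k}$. By (4.4) it then converges almost surely for every $\theta$.

Given $A$, the variance of $\widehat Q$ is at most $Cs(A)^2+Cn^{-1}\sum_Aq_j^2\theta_j^2$. Since $\max_Aq_j\le ns(A)$, Lemma 1(b) shows that the indices with $q_j>2nr$ contribute at most $Crs(A)$ to the last term. Taking expectations gives (4.2). ∎

We may assume that the claimed upper bounds are finite and that $\Omega_n>0$, since $\Omega_n=0$ forces $Q=0$ on $K$. Use the rule of Theorem 3 with $D=1$.

For $r=\Omega_n+\omega_n$, (4.2) and Lemma 1(c) give $\mathcal R_n[Q;K]\le Cr$.

For $r=\Omega_n$, (4.2) gives $\mathbb E_\theta(\widehat Q-Q)^2\le C(r^2+rQ)$. Moreover,
$$
\Big(\sqrt{\widehat Q_+}-\sqrt Q\Big)^2\le\min\big\{|\widehat Q-Q|,\ (\widehat Q-Q)^2/Q\big\}.
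$$
Use the first bound when $Q\le r$ and the second when $Q>r$. In both cases the expectation is at most $Cr$. ∎

### 4.4. Proof of Theorem 2(a)

By Lemmas 2 and 1(c), it suffices to find one selection rule $\widehat A$ with
$$
\mathbb E_\theta Q_{\widehat A^c}(\theta)\le Cr_k,\qquad\mathbb E_\theta s(\widehat A)^2\le Cr_k^2\qquad\text{for all }k\text{ and }\theta\in K_k. \tag{4.5}
$$
By Lemma 5 below we may work in model (2.2). We use only that $r_k\ge\Omega_n(D;K_k)$ and $2^{-D}Q^*\le r_k\le CQ^*$. So by Lemma 1(a), after changing $n$ and the $r_k$ by absolute factors, we may assume that three independent copies of $Y$ are available.

For each $k$, apply Theorem 3 for $K_k$ to the first two copies. Take the union of the two sets and remove the indices with $q_j>2nr_k/D$. Call the result $A_k$, but replace it by $\emptyset$ if $\sqrt D\,s(A_k)>Q^*$. Put
$$
p_k=\sqrt D\,s(A_k)+r_k\le CQ^*,\qquad\beta_k=Q_{A_k^c}(\theta).
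$$
When a replacement occurs, the new value of $\beta_k$ is at most $Q^*$, which is less than the old value of $\sqrt D\,s(A_k)$. Hence (3.1), (4.3) and Lemma 1(b) give
$$
\mathbb E_\theta(\beta_k^2+p_k^2)\le Cr_k^2,\qquad\theta\in K_k. \tag{4.6}
$$

From the third copy compute $T(B)=\sum_{j\in B}q_j(Y_j^2-1/n)$. Apply Lemma 1 of Laurent and Massart (2000) to the centred $\chi^2$ part and the Gaussian tail bound to the linear part. With probability at least $1-4e^{-x}$,
$$
|T(B)-Q_B|\le\tfrac12Q_B+2s(B)\sqrt x+6xn^{-1}\max_{j\in B}q_j.
$$
Let $\zeta\ge1$ be the least number such that, for all $k$ and $l$,
$$
|T(A_l\setminus A_k)-Q_{A_l\setminus A_k}|\le\tfrac12Q_{A_l\setminus A_k}+120\,\zeta p_l.
$$
Taking $x=10yD$ shows that, given the sets, $\mathbb P(\zeta>y)\le4M^2e^{-10yD}$ for $y\ge1$. So the conditional second moment of $\zeta-1$ is at most $4^{-D}$.

We choose among the sets by the Goldenshluger–Lepski comparison rule. Put
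$$
\Delta_k=\max_l\big(T(A_l\setminus A_k)-120p_l\big)_+,\qquad \hat k\in\arg\min_k(\Delta_k+p_k),\qquad\widehat A=A_{\hat k}.
$$
For $\theta\in K_k$ we have $\Delta_k\le\frac32\beta_k+C(\zeta-1)Q^*$, and therefore $\mathbb E_\theta\Delta_k^2\le Cr_k^2$. Furthermore,
$$
s(\widehat A)\le p_{\hat k}\le\Delta_k+p_k,\qquad
Q_{\widehat A^c}\le\beta_k+Q_{A_k\setminus\widehat A}\le\beta_k+2\Delta_{\hat k}+480\,\zeta p_k,
$$
and $\Delta_{\hat k}\le\Delta_k+p_k$. Together with (4.6) this proves (4.5). ∎

### 4.5. Proof of Theorem 4

Since $\int(f_\theta-1)=0$, the difference $\Psi(f_\theta)-\Psi(f_0)$ has constant sign and modulus at least $c\|\theta\|^2$. So (4.1) gives the lower bound $c\Omega_n$. For fixed $\theta\ne0$, the derivative of $t\mapsto\Psi(f_{t\theta})$ is bounded away from zero on $[1/4,1/2]$. The two-point argument of Section 4.2 gives the lower bound $cn^{-1/2}$.

For the upper bound, compute $\hat f$ from half of the sample and clip it to $[b,2]$. Put $w=H''(\hat f)$. By Taylor's formula around $\hat f$,
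$$
\int H(f)=\tfrac12\int w\,(f-1)^2+\int g_1f+g_0+O(\|f-\hat f\|_3^3),
$$
where the number $g_0$ and the bounded function $g_1$ depend only on $\hat f$. A sample mean estimates the linear term with error $Cn^{-1/2}$.

The quadratic term equals $\frac12\langle\Gamma\theta,\theta\rangle$ for a bounded symmetric operator $\Gamma$. From the second half of the sample form $A,\hat\theta',\hat\theta''$ as in Section 4.3, with $r=\Omega_n+n^{-1/2}$. Put $B=\Gamma-P\Gamma P$, where $P$ projects on the coordinates outside $A$. Then $B$ is bounded, has rank at most $2|A|$, and
$$
|\langle B\theta,\theta\rangle-\langle\Gamma\theta,\theta\rangle|\le CQ_{A^c}(\theta).
$$
By (4.3), (4.4) and $\mathbb E_\theta|A|\le Cn^2r^2$, the statistic $\langle B\hat\theta',\hat\theta''\rangle$ estimates $\langle\Gamma\theta,\theta\rangle$ with risk at most $Cr$. It remains to clip the resulting estimate of $\int H(f)$ to $H([b,2])$ and apply $G$. ∎

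## 5. Proofs of Proposition 1 and Theorem 3

In Sections 5.1–5.3 we work in the setting (3.2). Put $m(t,y)=\mathbb E[\theta\mid Y(t)=y]$, and write $\mathbb E_a$ for expectation given $a$. Let $\psi(x)=\min(x,x^2)$; functions of vectors act coordinatewise. Note that
$$
\mathbb E[\theta_i\mid a,\,Y(t)=y]=a_i\tanh(a_iy_i). \tag{5.1}
$$

### 5.1. Key lemma

**Lemma 3.** *Let $\kappa_i(t,y)\in(0,1]$ be measurable functions, bounded away from zero, such that $\sum_i\kappa_i^2m_i^2\le D$ for all $t\in[1,2]$ and all $y$. Put*
$$
\bar\kappa_i(a)=\exp\int_1^2\mathbb E_a\ln\kappa_i(t,Y(t))\,dt,\qquad b_i=\bar\kappa_i(a)\,a_i.
$$
*Then, with an absolute constant $c_1\in(0,1)$,*
$$
\mathbb E\exp\big\{c_1\langle\psi(b),\psi(b')\rangle\big\}\le2^D. \tag{5.2}
$$

*Proof.* Define
$$
X_i(t,a,y)=\kappa_i(t,y)\,a_i\tanh(a_i|y_i|),\qquad x_i(a)=\exp\int_1^2\mathbb E_a\ln X_i(t,a,Y(t))\,dt,
$$
with $x_i=0$ if $a_i=0$. We have $\tanh(a_i|y_i|)\ge\tanh(1)\min(1,a_i)\min(1,|y_i|)$. Given $a$, the density of $Y_i(t)$ is at most $(2\pi)^{-1/2}$, so $\mathbb E_a\ln\min(1,|Y_i(t)|)\ge-1$. Hence
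$$
x_i\ge c_0\bar\kappa_i\psi(a_i)\ge c_0\psi(b_i),\qquad c_0=\tanh(1)/e.
$$
We show that for every integer $k\ge1$
$$
\mu:=\mathbb E\langle x,x'\rangle^k\le e^{D/2}(4k)^k. \tag{5.3}
$$
As $k^k\le e^kk!$, this gives $\mathbb E\exp\{\langle x,x'\rangle/(12e)\}\le1+e^{D/2}/2\le2^D$. So (5.2) holds with $c_1=c_0^2/(12e)$.

**$1^0$. A random tuple of coordinates.** Assume that $\mu>0$. For $S=(i_1,\dots,i_k)\in\{1,\dots,N\}^k$ write $x^S=x_{i_1}\cdots x_{i_k}$ and $w(S)=\mathbb Ex^S$. Then $\mu=\sum_Sw(S)^2$. With $\pi$ the law of $a$, define a new law of $(a,S)$ by
$$
\widetilde{\mathbb P}(a,S)=\pi(a)\,x(a)^S\,w(S)/\mu.
$$
Given $(a,S)$, generate $\theta$ and $Y$ from $a$ as in (3.2).

For fixed $t$, let $p_a$ be the density of $Y(t)$ given $a$, and let $p=\sum_a\pi(a)p_a$. Let $p_S$ be the density of $Y(t)$ given $S$ under $\widetilde{\mathbb P}$. Put
$$
J(t)=\widetilde{\mathbb E}\ln\frac{p_S}{p}(Y(t)),\qquad
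\rho(t)=\widetilde{\mathbb E}\,\big\|\widetilde{\mathbb E}[X\mid S,Y(t)]\big\|^2,
$$
where $X=X(t,a,Y(t))$. The function $\rho$ is bounded.

**$2^0$. A lower bound on $J$ in terms of $\rho$.** Under any finitely supported prior, $Y$ is a diffusion whose drift is the posterior mean. Girsanov's theorem then gives the identity of Verdú (2010):
$$
J(t)=\frac12\int_0^t\widetilde{\mathbb E}\,\big\|\widetilde{\mathbb E}[\theta\mid S,Y(s)]-m(s,Y(s))\big\|^2ds.
$$
By (5.1), $\kappa_i\,|\widetilde{\mathbb E}[\theta_i\mid S,Y(s)]|=\widetilde{\mathbb E}[X_i\mid S,Y(s)]$. Multiply the $i$th coordinate inside the norm by $\kappa_i\le1$, and use $(u-v)^2\ge u^2/2-v^2$. This yields
$$
J(t)\ge\frac14\int_1^t\rho(s)\,ds-\frac D2,\qquad t\in[1,2]. \tag{5.4}
$$

**$3^0$. A lower bound on $\rho$ in terms of $J$.** Fix $t\in[1,2]$. In this step, let $a'$ be a conditionally independent copy of $a$ given $(S,Y(t))$ under $\widetilde{\mathbb P}$. Put $x'=x(a')$, $X'=X(t,a',Y(t))$ and $R=\langle X,X'\rangle$. Then $\widetilde{\mathbb E}R=\rho(t)$.

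The joint density of $(S,Y(t),a,a')$ is
$$
g=\pi(a)\pi(a')\,\frac{x^S\,x'^S\,p_a\,p_{a'}}{\mu\,p_S}.
$$
Compare it with
$$
g_0=\pi(a)\pi(a')\,\frac{p_a\,p_{a'}}{p}\cdot\frac{X^SX'^S}{R^k}\,\mathbf 1\{R>0\}.
$$
Since $\sum_SX^SX'^S=R^k$, the total mass of $g_0$ is at most one. Also $g_0>0$ almost everywhere on $\{g>0\}$. Hence $\widetilde{\mathbb E}\ln(g/g_0)\ge0$, which reads
$$
k\,\widetilde{\mathbb E}\ln R\ge\ln\mu+J(t)+k\,\delta(t),\qquad\delta(t):=\frac2k\,\widetilde{\mathbb E}\ln\frac{X^S}{x^S}.
$$
All terms are finite, because $R$ is bounded and $R^k\ge X^SX'^S$. By Jensen's inequality,
$$
\rho(t)\ge\mu^{1/k}\exp\{J(t)/k+\delta(t)\}. \tag{5.5}
$$
Under $\widetilde{\mathbb P}$, the process $Y$ is independent of $S$ given $a$. So the definition of $x$ gives $\int_1^2\delta(t)\,dt=0$.

**$4^0$. The differential inequality.** Put $z(t)=(4k)^{-1}\int_1^t\rho$ and $\gamma=(4k)^{-1}\mu^{1/k}e^{-D/(2k)}$. By (5.4) and (5.5), $\dot z\ge\gamma e^{z+\delta}$ almost everywhere. Therefore
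$$
1\ge\int_1^2\dot z\,e^{-z}\,dt\ge\gamma\int_1^2e^{\delta(t)}dt\ge\gamma.
$$
This is (5.3). ∎

### 5.2. Prior measure construction

**Lemma 4.** *Let $u_i>0$ satisfy $\mathbb Ea_i^2\le u_i$ and $\sum_iu_i\mathbb Ea_i^2=D$. Put $Z=D^{-1}\sum_iu_i\min\{v_i(4),u_i\}$, and suppose that $\mathbb E\min(Z,1)\ge1/16$.*

*(a) There is a function $b=b(a)$ with $0\le b\le a$ that satisfies (5.2) and $\mathbb E\sum_iu_ib_i^2\ge c_2D$.*

*(b) If moreover $\mathbb Ea_i^2\ge u_i/2$ for all $i$, then $b$ can be chosen so that (5.2) holds with $b^2$ in place of $\psi(b)$.*

*Proof.* (a) Define $\kappa_i$ by
$$
1/\kappa_i=1+|m_i|/u_i+D^{-1}\sum_lu_l|m_l|.
$$
If $m\neq0$, then $\kappa_i^2m_i^2\le Du_i|m_i|/\sum_lu_l|m_l|$. So Lemma 3 applies, and $b_i=\bar\kappa_ia_i$ satisfies (5.2). It remains to bound $\bar\kappa_i$ from below.

We use the following case of the reverse hypercontractive inequality [Borell (1982); see also Mossel, Oleszkiewicz and Sen (2013)]. Let $\xi,\eta$ be jointly Gaussian standard vectors with cross-covariance $\varrho I$, where $0\le\varrho\le2^{-1/2}$. Let $g$ be bounded away from zero and infinity. Then
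$$
\mathbb E\big(1/\mathbb E[g(\xi)\mid\eta]\big)\le\exp\{-\mathbb E\ln g(\xi)\}. \tag{5.6}
$$

Put $\Lambda_{i,t}=\mathbb E[1/\kappa_i(t,Y(t))\mid Y(4)]$ and $\Lambda_i=\int_1^2\Lambda_{i,t}\,dt$. The law of $Y(t)$ given $Y(4)$ does not depend on $\theta$. Given $\theta$, the squared correlation of $Y(t)$ and $Y(4)$ is $t/4\le1/2$. By the inequalities of Jensen and Hölder, followed by (5.6),
$$
\mathbb E[1/\Lambda_i\mid\theta]\le\exp\int_1^2\ln\mathbb E[1/\Lambda_{i,t}\mid\theta]\,dt\le\bar\kappa_i(a). \tag{5.7}
$$
In the last step we used that $\kappa_i$ is even in each coordinate of $y$, so that its law given $\theta$ depends only on $a$.

Write $\Lambda_i=1+w_i/u_i+D^{-1}\sum_lu_lw_l$, where $w_i=\int_1^2\mathbb E[\,|m_i(t,Y(t))|\mid Y(4)]\,dt$. For $t\le2$ we have $\mathbb E_a\,a_i|\tanh(a_iY_i(t))|\le3a_i^2$: use $|\tanh|\le1$ if $a_i\ge1$, and $|\tanh z|\le|z|$ otherwise. By (5.1), $\mathbb Ew_i\le3\mathbb Ea_i^2$.

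Let $L=384$, and define the events $E_i=\{w_i\le Lu_i\}$ and $E=\{\sum_lu_lw_l\le LD\}$. Markov's inequality gives
$$
\mathbb P(E^c)\le3/L,\qquad D^{-1}\sum_iu_i^2\,\mathbb P(E_i^c)\le3/L.
$$
On $E\cap E_i$ we have $\Lambda_i\le3L$. Since $\Lambda_i$ is a function of $Y(4)$, (5.7) yields
$$
\frac1D\sum_iu_i\mathbb E[a_i^2\bar\kappa_i]\ge\frac1D\sum_iu_i\,\mathbb E\frac{v_i(4)}{\Lambda_i}\ge\frac1{3L}\Big(\mathbb E\min(Z,1)-\frac6L\Big). \tag{5.8}
$$
The right side is at least an absolute constant as soon as $\mathbb E\min(Z,1)\ge1/32$. The Cauchy–Schwarz inequality and $\sum u_i\mathbb Ea_i^2=D$ now give $\sum u_i\mathbb E[a_i^2\bar\kappa_i^2]\ge cD$.

(b) Now $\sum u_i^2\le2D$. Put $T_i=20\max(1,\sqrt{u_i})$. Let $v_i^*$ and $Z^*$ be defined like $v_i(4)$ and $Z$, with $a_i^2\mathbf 1\{a_i\le T_i\}$ in place of $a_i^2$. By Chebyshev's inequality,
$$
\mathbb E\min\{v_i(4)-v_i^*,u_i\}\le u_i\,\mathbb P(|Y_i(4)|>2T_i)+\mathbb E\big[a_i^2;\ a_i>T_i,\ |Y_i(4)|\le2T_i\big]\le\Big(\frac1{80}+\frac1{400}\Big)u_i.
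$$
Hence $\mathbb E(Z-Z^*)\le1/32$ and $\mathbb E\min(Z^*,1)\ge1/32$. Repeating (5.8) with the indicator included gives
$$
\sum_i u_i\,\mathbb E\big[b_i^2\mathbf 1\{a_i\le T_i\}\big]\ge cD.
$$

Put $\tilde b_i=b_i\mathbf 1\{a_i\le T_i\}/40$. If $u_i\le1$, then $\tilde b_i^2\le\psi(b_i)/2$. If $u_i>1$, then $\tilde b_i^2\le u_i/4$. Thus
$$
\langle\tilde b^2,\tilde b'^2\rangle\le\tfrac12\langle\psi(b),\psi(b')\rangle+D/8,
$$
and $\mathbb E\exp\{c_1\langle\tilde b^2,\tilde b'^2\rangle\}\le2^{D/2}e^{D/8}\le2^D$. So $\tilde b$ has the required properties. ∎

### 5.3. Proof of Proposition 1

**$1^0$. Use of the hypothesis.** Let $b\ge0$ take finitely many values in $K$ and satisfy (5.2). We claim that
$$
\mathbb E\sum_i\tau_ib_i^2\le2D/c_1. \tag{5.9}
$$
Split $b$ into its coordinates that are at most one and those that exceed one. Multiply each part by $\sqrt{c_1}$ and attach independent signs. Since $\ln\cosh z\le\min(z,z^2)$ for $z\ge0$, both resulting priors satisfy $\mathbb Ee^{\langle\theta,\theta'\rangle}\le2^D$. The hypothesis of the proposition gives (5.9).

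**$2^0$. Potentials.** Put
$$
\Pi(t)=D^{-1}\sum_i\tau_i\min\{v_i(t),\tau_i\},\qquad F(t)=\mathbb E\,\Pi(t).
$$
We must show that $F(1)\le C$. The $v_i$ are martingales, so $\Pi$ is a bounded supermartingale. Let $\chi_x(v)=v/(v+x)$, and for integers $l,h\ge1$ define
$$
V_l(t)=2^l\chi_{2^l}(\Pi(t)),\qquad U_h(t)=D^{-1}\sum_i\tau_i^2\,\chi_{2^h\tau_i}(v_i(t)).
$$
These are nonnegative supermartingales bounded by $\Pi(t)$. Each summand of $U_h$ is itself a supermartingale.

Let $x/2\le v\le2x$, and let $\hat v\ge0$ be a random variable with $\mathbb E\hat v\le v$. Subtracting the tangent of $\chi_x$ at $v$ gives
$$
\chi_x(v)-\mathbb E\chi_x(\hat v)\ge\mathbb E\frac{x(\hat v-v)^2}{(v+x)^2(\hat v+x)}\ge\frac1{216}\,\mathbb P(\hat v\le3v/4). \tag{5.10}
$$

Write $\mathbb E_t$ and $\mathbb P_t$ for conditioning on the path up to time $t$, and put $\delta_{l,h}=12\cdot2^{-(l+h)/2}$. In steps $3^0$–$5^0$ we prove that there is an absolute constant $C_0$ with the following property. If $2^l\ge C_0$ and $2^l\le\Pi(t)<2^{l+1}$, then
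$$
c\,\Pi(t)\le\big[V_l(t)-\mathbb E_tV_l(t+\delta_{l,0})\big]+\sum_{h\ge1}\big[U_h(t)-\mathbb E_tU_h(t+\delta_{l,h})\big]. \tag{5.11}
$$

**$3^0$. Stable groups of coordinates.** Fix $t$ and the path up to time $t$. Write $v_i=v_i(t)$ and $\Pi=\Pi(t)$. Define the groups
$$
I_0=\{i:v_i<\tau_i\},\qquad I_h=\{i:2^{h-1}\tau_i\le v_i<2^h\tau_i\},\quad h\ge1,
$$
and put $\Pi_h=D^{-1}2^{-h}\sum_{I_h}\tau_iv_i$. The group $I_0$ contributes exactly $\Pi_0$ to $\Pi$. For $h\ge1$, the group $I_h$ contributes $D^{-1}\sum_{I_h}\tau_i^2\in[\Pi_h,2\Pi_h]$.

Call $h\ge0$ *large* if $\Pi_h\ge2^{-h}\Pi/8$. For large $h$ put
$$
\lambda_h=2^{-h}\Pi_h^{-1/2},\qquad
Z_h=\frac1{D\Pi_h}\sum_{i\in I_h}\tau_i\min\big\{2^{-h}v_i(t+\delta_{l,h}),\ \tau_i\big\}.
$$
Then $4\lambda_h\le\delta_{l,h}$, and $\lambda_h\le1$ provided $C_0\ge8$. Call a large $h$ *stable* if $\mathbb E_t\min(Z_h,1)\ge1/16$.

For stable $h$ we apply Lemma 4 to the posterior law of $(\sqrt{\lambda_h}\,a_i)_{i\in I_h}$, with $u_i=\tau_i\Pi_h^{-1/2}$. The moment conditions of the lemma hold, including the one in part (b) when $h\ge1$.

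To check the condition on $Z$, realize the observation at time $4$ in that lemma as
$$
\epsilon_i\,\lambda_h^{-1/2}\big(Y_i(t+4\lambda_h)-Y_i(t)\big),\qquad i\in I_h,
$$
with new independent signs $\epsilon_i$ that are not observed. The posterior mean of $a_i^2$ given this observation is a conditional expectation of $v_i(t+\delta_{l,h})$. The variable $Z$ is obtained by substituting these posterior means in the formula for $Z_h$. By concavity, $\mathbb E_t\min(Z,1)\ge\mathbb E_t\min(Z_h,1)\ge1/16$.

So under the posterior there is a vector $b^{(h)}\le a$, supported on $I_h$, that satisfies (5.2) and
$$
\mathbb E_t\sum_i\tau_i\big(b_i^{(h)}\big)^2\ge c_2D\sqrt{\Pi_h}. \tag{5.12}
$$
For $h\ge1$ it satisfies the stronger form of (5.2) given in Lemma 4(b).

**$4^0$. The case $\Pi_0\ge\Pi/2$.** If $C_0$ is large, (5.9) and (5.12) show that $h=0$ is not stable. Hence $\mathbb P_t(Z_0\le1/2)\ge7/8$. The contribution to $\Pi$ of the coordinates outside $I_0$ cannot increase. So on this event
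$$
\Pi(t+\delta_{l,0})\le\Pi-\Pi_0/2\le3\Pi/4.
$$
By (5.10), the first bracket in (5.11) is at least $c\Pi$.

**$5^0$. The case $\Pi_0<\Pi/2$.** Now $\sum_{h\ge1}\Pi_h\ge\Pi/4$, and the large indices contribute at least $\Pi/8$ to this sum. Let $\Pi^*$ be the contribution of the stable ones. If $\Pi^*>0$, put
$$
b=\sum_{h\ge1\ \text{stable}}(\Pi_h/\Pi^*)^{1/4}\,b^{(h)}\le a.
$$
The groups are disjoint, so $\langle b^2,b'^2\rangle$ is a convex combination of the corresponding products for the $b^{(h)}$. By convexity of the exponential, and since $\psi(b)\le b^2$, the vector $b$ satisfies (5.2). By (5.12) and (5.9),
$$
c_2D\sqrt{\Pi^*}\le\mathbb E_t\sum_i\tau_ib_i^2\le2D/c_1.
$$
Hence $\Pi^*\le\Pi/16$ if $C_0$ is large. The large unstable indices therefore contribute at least $\Pi/16$.

Let $h\ge1$ be such an index. Since $Z_h\le2$, we have $\mathbb E_tZ_h\le1/8$. If $i\in I_h$ and $v_i(t+\delta_{l,h})>3v_i/4$, the $i$th minimum in $Z_h$ is at least $3\tau_i/8$. Consequently
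$$
D^{-1}\sum_{i\in I_h}\tau_i^2\,\mathbb P_t\big(v_i(t+\delta_{l,h})\le3v_i/4\big)\ge\Pi_h-\tfrac83\,\Pi_h\,\mathbb E_tZ_h\ge\tfrac23\Pi_h.
$$
By (5.10), the $h$th bracket in (5.11) is at least $c\Pi_h$. Summing over $h$ completes the proof of (5.11).

**$6^0$. Integration over time.** A nonnegative nonincreasing function $g$ satisfies $\int_s^\infty[g(t)-g(t+\delta)]\,dt\le\delta g(s)$. All brackets in (5.11) are nonnegative on the whole probability space. Sum (5.11) over $l\ge l_0$, where $2^{l_0}\ge C_0$, then take expectations and integrate:
$$
\int_s^\infty\mathbb E\big[\Pi(t);\ \Pi(t)\ge2^{l_0}\big]\,dt\le CF(s)\sum_{l\ge l_0}\sum_{h\ge0}\delta_{l,h}\le C_12^{-l_0/2}F(s).
$$
Since $F$ is nonincreasing, restricting the integral to $[s,2s]$ gives
$$
F(2s)\le2^{l_0}+C_1s^{-1}2^{-l_0/2}F(s).
$$
For $s\le1/2$ take the least $l_0$ with $2^{l_0}\ge\max\{C_0,(8C_1/s)^2\}$. Then $F(2s)\le C_2s^{-2}+F(s)/8$. The finite number $F^*=\sup_{0<t\le1}t^2F(t)$ thus satisfies $F^*\le4C_2+F^*/2$. Hence $F(1)\le8C_2$. ∎

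### 5.4. Proof of Theorem 3

**$1^0$. The Gaussian model.** Rescale $\theta$ and $K$ by $\sqrt n$, so that the noise has unit variance, and put $\tau_j=Dq_j/(nr)$. The condition $r\ge\Omega_n(D)$ implies the hypothesis of Proposition 1 on every finite set of coordinates with $\tau_j>0$.

A selection rule is a sequence $g$ of measurable functions $g_j(Y)\in[0,1]$, the probabilities of including $j$ in $A$. Define its loss by
$$
\ell(g,\theta)=\sum_j\big[\tau_j\theta_j^2\,\mathbb E_\theta(1-g_j)+\tau_j^2\,\mathbb E_\theta g_j\big].
$$
The bounds (3.1) follow once we find $g$ with $\ell(g,\theta)\le C'D$ on $K$.

Let $\pi$ be a prior on points $\theta^1,\dots,\theta^k\in K$. Choose finitely many coordinates with $\tau_j>0$, outside which $\sum\tau_j\theta_j^2\le1$ at each of these points. Let $a$ be the vector of the $|\theta_j|$ on the chosen coordinates, with $\theta\sim\pi$. Put $g_j=\mathbf 1\{v_j(1)\ge\tau_j\}$ there and $g_j=0$ elsewhere. This rule has finite losses. It is even in each coordinate of $Y$, so its loss does not depend on the signs of $\theta$. By Proposition 1,
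$$
\mathbb E_\pi\ell(g,\theta)\le1+\mathbb E\sum_j\tau_j\min\{v_j(1),\tau_j\}\le C'D. \tag{5.13}
$$

All $\mathbb P_\theta$ are equivalent to $\mathbb P_0$. The set of rules is convex and compact in the product of the weak\* topologies of $\mathbb L_\infty(\mathbb P_0)$, and $\ell(\cdot,\theta)$ is affine and lower semicontinuous. Hence the vectors of $\mathbb R^k$ that dominate $(\ell(g,\theta^i))_{i\le k}$ for some $g$ form a closed convex set.

If this set did not contain $(C'D,\dots,C'D)$, a separating hyperplane would give a prior contradicting (5.13). So the closed sets $\{g:\ell(g,\theta)\le C'D\}$, $\theta\in K$, have the finite intersection property. By compactness they have a common point.

**$2^0$. The density model.** Apply step $1^0$ with $n/2$ and $2r$ in place of $n$ and $r$, as Lemma 1(a) permits. The left sides of (3.1) are nonnegative combinations of exclusion and inclusion probabilities. The following lemma therefore completes the proof. ∎

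**Lemma 5.** *Let $K$ be a solid class of densities, and let $(g_j)$ be a selection rule in model (2.2) with $n/2$ in place of $n$. There is a randomized set $A$ based on $X_1,\dots,X_n$ such that, for all $\theta\in K$ and all $j$,*
$$
\mathbb P_\theta(j\in A)\le8\,\mathbb E_\theta g_j,\qquad\mathbb P_\theta(j\notin A)\le8\,\mathbb E_\theta(1-g_j).
$$

## 6. Appendix

### 6.1. Proof of Lemma 5

Suppose first that the sample size is a Poisson variable $\nu$ with mean $n$. For a finitely supported sequence $h$ write $h(x)=\sum h_j\varphi_j(x)$, and put
$$
e_h=\exp\{\langle h,Y\rangle-\|h\|^2/n\},\qquad\tilde e_h=\prod_{i\le\nu}\big(1+h(X_i)/n\big).
$$
Both variables have mean $e^{\langle h,\theta\rangle}$. For two such sequences $h$ and $k$,
$$
\mathbb E_\theta e_he_k-\mathbb E_\theta\tilde e_h\tilde e_k=e^{\langle h+k,\theta\rangle}\,e^{n^{-1}\int hkf_\theta}\Big(e^{n^{-1}\int hk\,(2f_0-f_\theta)}-1\Big).
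$$
By (2.1) and the Schur product theorem, this kernel is positive semidefinite. So the linear map $e_h\mapsto\tilde e_h$ preserves means and does not increase second moments, for all $\theta\in K$ at once.

The span of the $e_h$ is dense in $\mathbb L_4(\mathbb P_0)$. Indeed, a variable in $\mathbb L_{4/3}(\mathbb P_0)$ orthogonal to all $e_h$ vanishes, by uniqueness of Laplace transforms and martingale convergence. Approximate $g_j$ in $\mathbb L_4(\mathbb P_0)$ by elements of the span at a geometric rate. By the Cauchy–Schwarz inequality, the rate is also geometric in every $\mathbb L_2(\mathbb P_\theta)$. So the images converge, almost surely and in mean square under every $\theta\in K$, to one statistic $\tilde g_j$. Since $e_0=\tilde e_0=1$,
$$
\mathbb E_\theta\tilde g_j^2\le\mathbb E_\theta g_j,\qquad\mathbb E_\theta(1-\tilde g_j)^2\le\mathbb E_\theta(1-g_j).
$$
The set $A=\{j:\tilde g_j\ge1/2\}$ satisfies the claim with $4$ in place of $8$.

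With $n$ observations, draw $\nu$ conditionally on $\nu\le n$. Since $\mathbb P(\nu\le n)\ge1/2$, this at most doubles each probability. ∎

### 6.2. Proof of Proposition 2

By scaling we may take $n=1$. Put $\ell_j=\ln(e+N/j^2)$ and $\Gamma=\sup_{\theta\in K}\sum_j\min(\theta_{(j)}^2,\ell_j)$.

*Upper bound.* By (2.3), any prior in the definition of $\Omega_1$ has
$$
\mathbb E\sum_j\theta_j^{2k}\le\sqrt{N(2k)!}\le\sqrt N\,2^kk!.
$$
In particular $\mathbb E\|\theta\|^2\le2\sqrt N$, and $T=N^{-1/2}\sum_j(e^{\theta_j^2/4}-1)$ has mean at most one. Moreover,
$$
\theta_{(j)}^2\le4\ln(1+T\sqrt N/j)\le4(1+T)\ell_j.
$$
Hence $\|\theta\|^2\le4(1+T)\Gamma$ and $\mathbb E\|\theta\|^2\le8\Gamma$.

*Lower bound.* Choose $b\in K$ with $b\ge0$, $b_j^2\le\ell_j$ and $\frac12\min(\sqrt N,\Gamma)\le\|b\|^2\le\sqrt N$. Treating $j\le\sqrt N$ and $j>\sqrt N$ separately gives $\sum_jb_j^2e^{b_j^2/4}\le C\sqrt N$.

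Let $\theta$ be a uniformly random signed permutation of $\sqrt\gamma\,b$, where $\gamma\le1/2$. Put $d_{jl}=\cosh(\gamma b_jb_l)-1$. Then $d_{jl}\le\gamma^2b_j^2b_l^2e^{(b_j^2+b_l^2)/4}$, so $\sum_{j,l}d_{jl}\le C\gamma^2N$. Since $N(N-1)\cdots(N-k+1)\ge(N/e)^k$, for a uniform permutation $\varsigma$ we get
$$
\mathbb Ee^{\langle\theta,\theta'\rangle}=\mathbb E\prod_j(1+d_{j\varsigma(j)})\le\sum_{k\ge0}\frac1{k!}\Big(\frac eN\sum_{j,l}d_{jl}\Big)^k\le e^{C\gamma^2}.
$$
This is at most $2$ for a small absolute $\gamma$, so $\Omega_1\ge\gamma\|b\|^2$. ∎
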